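\documentclass[12pt]{amsart}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Zp}{\mathbb{Z}_p}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\Zpb}{\overline{\mathbb{Z}}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\HH}{\mathrm{H}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\len}{\mathrm{length}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Ainf}{\mathbf{A}_{\mathrm{inf}}}
\newcommand{\Acr}{\mathbf{A}_{\mathrm{cris}}}
\newcommand{\BdR}{\mathbf{B}^+_{\mathrm{dR}}}
\newcommand{\Dcr}{\mathbf{D}_{\mathrm{cris}}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fP}{\mathfrak{P}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\ho}{\mathbin{\hat{\otimes}}}

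\title[Integral Zariski density]{Conductors of crystabelline deformation rings and integral Zariski density of crystabelline representations.}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $K$ be a $p$-adic field, and let $\Spec\,R^\nu$ be an irreducible component of the framed deformation space of a $d$-dimensional mod $p$ representation of $G_K$. Crystalline points are known to be Zariski dense in its generic fibre. We extend the density theorem to the special fibre: an element of $R^\nu[1/p]$ which is integral at all benign crystabelline points of one fixed regular weight lies in $R^\nu$. There is no hypothesis on $p$, $K$, $d$ or the residual representation. The statement fails for crystalline points, and we determine, up to a logarithmic factor, how much ramification is needed.
\end{abstract}

\maketitle
\pagestyle{plain}
\setcounter{tocdepth}{2}
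\tableofcontents

\section{Introduction.}
\subsection{Background.}
Fix a finite extension $K$ of $\Qp$ and a continuous representation $\bar\rho:G_K\to\GL_d(\F)$ over a finite field of characteristic $p$. Let $R$ be its framed deformation ring and $\mathfrak X$ the rigid generic fibre of $R$. For $K=\Qp$ and $d=2$, Colmez \cite{Co08} and Kisin \cite{Ki10} used the infinite fern to show, under mild hypotheses, that crystalline points are Zariski dense in $\mathfrak X$. Nakamura \cite[Theorems 1.6, 1.7]{Na13} proved the density of benign crystalline points for $d=2$ and arbitrary $K$, for odd $p$ and under conditions on $\bar\rho$. After further work of Chenevier \cite{Ch13}, Nakamura \cite{Na14} and Iyengar \cite{Iy20}, B\"ockle, Iyengar and Pa\v{s}k\=unas \cite{BIP23b} proved the density of crystalline points for all $p$, $K$, $d$ and $\bar\rho$.

One can also fix the Hodge--Tate weights and let the inertial type vary. Density in $\Spec\,R[1/p]$ was studied in this setting by Hellmann--Schraen \cite{HS16} and Emerton--Pa\v{s}k\=unas \cite{EP20}, and was proved for $p\nmid 2d$ in \cite[\S6]{BIP23a}. For groups other than $\GL_d$, see \cite{Ao24} and \cite{CMQ26}.

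All these theorems concern characteristic zero. They allow one to check an identity in $R$ at de Rham points, but they do not allow one to check a congruence or an integrality statement there. Indeed, a Zariski dense set can lie inside a tube $\{|f|\leq|p|\}$ around a proper closed subset of the special fibre, and the set of crystalline points does (Proposition \ref{sharp}).

In this article we prove the integral form of the density theorem (Theorem \ref{A} and Corollaries \ref{B}, \ref{C}). It says that the benign crystabelline points of any fixed regular weight lie in no such tube, and therefore compute the supremum norm of every element of $R$.

\subsection{Overview.}
Let $\mu\subset K^\times$ be the group of $p$-power roots of unity. For a character $\nu$ of $\mu$, let $R^\nu$ be the quotient of $R$ on which $\det\rho|_\mu=\nu$. By \cite{BIP23a}, these quotients give the irreducible components of $\Spec\,R$. We fix $\nu$ and a regular weight $\mathbf k=(k_{\sigma,1}>\dots>k_{\sigma,d})_{\sigma}$, and put
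$$a:=d^2+[K:\Qp]\frac{d(d-1)}2,\qquad b:=[K:\Qp]\frac{d(d+1)}2 .$$
For $m\geq1$, let $K_m$ be the Lubin--Tate extension of $K$ with group $(\cO_K/p^m)^\times$. Let $\Sigma_m$ be the set of points $x:R^\nu\to\Zpb$ such that $\rho_x$ has weight $\mathbf k$, is crystalline over $K_m$, and $\mathrm{Gal}(K_m/K)$ acts on $\Dcr^{K_m}(\rho_x)$ by $d$ distinct characters. Let $R_m$ be the image of $R^\nu$ in $\prod_{\Sigma_m}\Zpb$.

In \S2 we measure how far $R_m$ is from its normalization $\widetilde R_m$.

\begin{thm}[Theorem \ref{cond}]\label{I1}
There are integers $c_m=O(m)$ such that $p^{c_m}(\widetilde R_m)_\fp\subseteq (R_m)_\fp$ for every minimal prime $\fp$ over $pR_m$.
\end{thm}

The bound is logarithmic in $[K_m:K]$. It comes from a comparison of torsion crystalline extension classes with $\HH^1_f$. Over a fixed field, such a comparison was obtained by Newton--Thorne \cite{NT23} from the work of Liu \cite{Li07}. Related explicit bounds appear in \cite{GL25} and \cite{Mi26}. We obtain the dependence on $m$ from Dwork's trick.

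In \S3 and \S4 we show that the special fibre of $R_m$ is thick. It is supported on the pullback $V(J)\subset\Spec\,R$ of the reduced Emerton--Gee stack, which has codimension $b$ in $\Spec\,R/\varpi$.

\begin{thm}[Theorem \ref{thick}]\label{I2}
Let $\fp$ be a minimal prime over $J$. There is an integer $C>0$ such that, for all large $m$,
$$\len\,(R_m)_\fp/(\varpi,\fp^{Cmp^m})\geq C^{-1}p^{mb}.$$
\end{thm}

The proof uses Taylor--Wiles--Kisin patching. The patched module of \cite{CEGGPS} requires $p\nmid2d$. To treat every prime, we patch $P$-ordinary forms (compare \cite{BD20}) on a unitary group of large prime rank. In \S3 we do this for sums of characters. In \S4 we pass to every $\bar\rho$ by means of the stack, as Emerton and Gee do for Breuil--M\'ezard cycles in \cite[\S8]{EG23}.

In \S5 we compare the two theorems with a Hilbert--Samuel function. Deducing a dimension bound from a count and a bound on nilpotence is the idea of the nilpotence method of Bella\"iche and Medvedovsky \cite{BK15}, \cite{Me18}. Recall from \cite[Definition 1.3]{Na13} that a crystabelline representation of regular weight is \emph{benign} if the ratios of its Frobenius eigenvalues avoid $1,q^{\pm1}$ and all its $d!$ triangulations are non-critical. Our main result is the following.

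\begin{thm}\label{A}
Let $p$, $K$, $d$, $\bar\rho$, $\nu$ and the regular weight $\mathbf k$ be arbitrary, and let $f\in R^\nu\setminus\varpi R^\nu$. There is a constant $C$ such that, for every sufficiently large $m$, there is a benign point $x\in\Sigma_m$ with
$$v_p(f(x))\leq C\,m^b\,p^{-m}.$$
\end{thm}

\begin{corollary}\label{B}
Let $\Sigma$ be the set of benign points of $\bigcup_m\Sigma_m$. Then
$$R^\nu=\{f\in R^\nu[1/p]\mid f(x)\in\Zpb\text{ for all }x\in\Sigma\},$$
and $R^\nu/\varpi^n\to\prod_{\Sigma}\Zpb/\varpi^n$ is injective for every $n\geq1$.
\end{corollary}

\begin{corollary}\label{C}
Let $f\in R^\nu\setminus\varpi R^\nu$ and $\epsilon>0$. The benign crystabelline points $x$, of arbitrary regular weight, with $v_p(f(x))<\epsilon$ are Zariski dense in the rigid generic fibre $\mathfrak X^\nu$ of $R^\nu$.
\end{corollary}

There is also a version with fixed determinant (Corollary \ref{det}). The factor $p^{-m}$ in Theorem \ref{A} cannot be improved, even if all weights are allowed (Proposition \ref{sharp}). We do not know whether the factor $m^b$ can be removed.

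\subsection*{Notation.}
We write $\cO_K$, $\fm_K$, $\pi_K$, $q$, $e_K$ and $n_K$ for the ring of integers, the maximal ideal, a fixed uniformizer, the residue cardinality, the ramification index and the degree of $K$. We write $K_0$ for its maximal unramified subfield, and put $\varphi_q:=\varphi^{[K_0:\Qp]}$. The reciprocity map sends $\pi_K$ to a geometric Frobenius, and we use it to view characters of $G_K$ as characters of $K^\times$. The cyclotomic character $\chi_p$ has Hodge--Tate weight $1$, and $v_p(p)=1$.

The coefficient field $E$ has ring of integers $\cO$, uniformizer $\varpi$ and residue field $\F$. Our statements are insensitive to enlarging $E$, and we do so freely. We always assume that $E$ receives all embeddings $\sigma$ of $K$ and that $E(\mu_{p^\infty})/E$ is totally ramified. The normalization of a reduced ring $B$ is $\widetilde B$.

\section{Conductors of crystabelline deformation rings.}
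\subsection{Review of deformation rings.}
By \cite[Theorems 1.1, 1.2]{BIP23a}, $R^\nu$ is an $\cO$-flat normal domain, and $R^\nu/\varpi$ is a domain of dimension $d^2(1+n_K)=a+b$. The space $\mathfrak X^\nu$ is irreducible \cite[\S3]{BIP23b}.

The ring $R_m$ is reduced and $\cO$-flat. By \cite[Corollary 2.7.7, Theorem 3.3.8]{Ki08}, it is zero or equidimensional of dimension $a+1$, and $R_m[1/p]$ is regular. Moreover, a map from $R^\nu$ to a finite local $E$-algebra factors through $R_m$ if and only if its closed point lies in $\Sigma_m$ and the corresponding representation is crystalline over $K_m$.

We also use the following standard fact.
\begin{itemize}
\item[($*$)] A successive extension of de Rham characters, or of de Rham $B$-pairs of rank one, is de Rham if for every $\sigma$ the weights strictly decrease from subobject to quotient. If its inertial type is a sum of distinct characters, it is potentially crystalline.
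\end{itemize}
The first statement holds because $\HH^1(G_K,t^j\BdR)=0$ for $j\geq1$. The second holds because the monodromy operator is nilpotent and commutes with inertia.

\subsection{Estimates for periods.}
Fix $h\geq1$ and put $L:=K_m$. Let $\mathrm{Lat}_m$ be the category of finite free $\Zp$-representations $T$ of $G_K$ such that $T[1/p]$ is crystalline over $L$ with weights in $[-h,h]$. In this subsection, the constants in $O(m)$ depend only on $K$ and $h$. In particular they do not depend on the rank of $T$.

We norm $\mathbf B^+_{\mathrm{cris}}$ by the lattice $\Acr$, and $\BdR/t^n$ by the image of $\Ainf$. Their tensor products with $T$ carry the induced norms. We call an element \emph{moderate} if its norm is at most $p^{O(m)}$.

Let $\pi$ be a uniformizer of $L$. Let $P(u)$ be its Eisenstein polynomial over $\cO_{K_0}$, of degree $e=p^{O(m)}$, and let $\pi^\flat$ be a system of $p$-power roots of $\pi$.

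\begin{lemma}\label{period}
For $T\in\mathrm{Lat}_m$, there is a $K_0$-basis of $\Dcr^L(T[1/p])$ whose matrix $\Pi$ with respect to a basis of $T$ has the following property: the entries of $\Pi$ and $\Pi^{-1}$ lie in $p^{-O(m)}t^{-h}\Acr$.
\end{lemma}
\begin{proof}
Put $T':=T(-h)$ and $r:=2h$. Embed $\mathfrak S:=\cO_{K_0}[[u]]$ in $\Ainf$ by $u\mapsto[\pi^\flat]$, and let $S\subset\Acr$ be Breuil's ring. Let $\mathfrak M$ be the covariant Breuil--Kisin module of $T'|_{G_L}$, which has height at most $r$, and put $M:=\varphi^*\mathfrak M$. There is a $\varphi$-equivariant injection
$$\Ainf\otimes_{\mathfrak S}M\hookrightarrow\Ainf\otimes T'$$
whose cokernel is killed by $([\varepsilon]-1)^r$. It identifies the image of the unique $\varphi$-equivariant section of $S[1/p]\otimes M\to(M/uM)[1/p]$ with $\Dcr^L(T'[1/p])$. For these facts, see \cite[1.2.6, 2.1.5, 2.1.15]{Ki06} and \cite[Theorem 3.2.2]{Li07}. Since $[\varepsilon]-1$ divides $t$ in $\mathbf B^+_{\mathrm{cris}}$, it suffices to show that the matrix $Y$ of this section and its inverse have entries in $p^{-O(m)}S$.

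Let $\Phi$ be the matrix of $\varphi$ on $M$ and let $\Phi_0$ be its constant term. Then $Y$ is the limit of
$$Y_j:=\Phi\,\varphi(\Phi)\cdots\varphi^{j-1}(\Phi)\cdot\varphi^{j-1}(\Phi_0)^{-1}\cdots\Phi_0^{-1},\qquad Y_0=1.$$
As $\varphi(P)/p\in S^\times$, the matrices $p^r\Phi^{-1}$ and $p^r\Phi_0^{-1}$ have entries in $S$. Also $\varphi^j(\Phi)\equiv\varphi^j(\Phi_0)$ modulo $u^{p^j}$, and $u^{pe}\in pS$. Hence both $Y_{j+1}-Y_j$ and $Y_{j+1}^{-1}-Y_j^{-1}$ have entries in
$$p^{\lfloor p^{j-1}/e\rfloor-r(j+1)}S.$$
The exponent tends to infinity with $j$, and its minimum is at least $-O(1+\log e)=-O(m)$.
\end{proof}

\begin{lemma}\label{OL}
The elements of $\cO_L$ are moderate in $\BdR/t^{2h}$.
\end{lemma}
\begin{proof}
Put $n:=2h$, let $A$ be the image of $\Ainf$ in $\BdR/t^n$, and put $w:=P'([\pi^\flat])\in A$. The element $\theta(w)=P'(\pi)$ divides $p^s$ for $s=1+v_p(e)=O(m)$, so $w$ divides $p^{sn}$ in $A$.

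Write $\pi=[\pi^\flat]+z$, so that $z^n=0$. Taylor's formula gives
$$z=-w^{-1}\Big(P([\pi^\flat])+\sum_{2\leq j<n}c_jz^j\Big),\qquad c_j\in A.$$
Substituting this identity into itself $n$ times expresses $z$ as a polynomial in $w^{-1}$ over $A$, of degree bounded in terms of $n$. So $z$ is moderate. Finally, $\cO_L=\cO_{K_0}[\pi]\subseteq\sum_{j<n}Az^j$.
\end{proof}

\begin{lemma}\label{split}
Let $\ell:T\to\Zp$ be a surjection in $\mathrm{Lat}_m$. There are $G_K$-invariant elements
$$\alpha\in p^{-O(m)}t^{-h}\Acr\otimes T,\qquad \beta\in\BdR/t^h\otimes T,$$
such that $\beta$ is moderate and $\ell(\alpha)=\ell(\beta)=1$.
\end{lemma}
\begin{proof}
Let $(d_i)$ be the basis of Lemma \ref{period}. Choose an $\cO_L$-basis $(d'_i)$ of $\bigoplus\cO_Ld_i$ adapted to the Hodge filtration, with $d_i'$ of degree $j_i$. Then $(t^{-j_i}d'_i)$ is a basis of $\BdR\otimes T$. Take $y\in T$ with $\ell(y)=1$, and write $y=\sum b_id'_i$ with $b_i\in t^{-j_i}\BdR$.

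The $b_i$ and the coordinates of the $d_i'$ lie in $p^{-O(m)}t^{-h}\cO_L\Acr$. An element of this module which lies in $\BdR$ is moderate in $\BdR/t^h$. This follows from Lemma \ref{OL}, because $\Acr\to\BdR/t^{2h}$ is bounded and $t^h:\BdR/t^h\to\BdR/t^{2h}$ is a closed embedding.

Now $\ell(d'_i)\in L$ vanishes if $j_i>0$, and $\theta(b_i)=0$ if $j_i<0$. Therefore
$$1=\sum_{j_i=0}\theta(b_i)\ell(d'_i).$$
So $v_p(\ell(d'_i))\leq O(m)$ for some $i$ with $j_i=0$. Since $d_i'$ is an $\cO_L$-combination of the $d_j$, also $v_p(\ell(d_j))\leq O(m)$ for some $j$. The elements $d_j/\ell(d_j)$ and $d'_i/\ell(d'_i)$ have the required properties with $G_L$ in place of $G_K$. Averaging over $\mathrm{Gal}(L/K)$ costs a factor $p^{O(m)}$.
\end{proof}

For $T\in\mathrm{Lat}_m$, the group $\HH^1_f(G_K,T)$ consists of the classes of those extensions of $\Zp$ by $T$ which lie in $\mathrm{Lat}_m$.

\begin{prop}\label{cup}
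Let $T_1,T_2\in\mathrm{Lat}_m$ and $a_i\in\HH^1_f(G_K,T_i)$. Assume that $\varphi_q=q^{-1}$ on $\Dcr^K(T_1[1/p])$. Then $a_1\cup a_2\in\HH^2(G_K,T_1\otimes T_2)$ is killed by $p^{O(m)}$.
\end{prop}
\begin{proof}
We use the fundamental exact sequence of Banach spaces
$$0\to\Qp\to X:=(t^{-h}\mathbf B^+_{\mathrm{cris}})^{\varphi=1}\to Y:=t^{-h}\BdR/\BdR\to0 .$$
Let $\alpha$ be given by Lemma \ref{split} for the extension $a_1$. The element $(\varphi-1)\alpha$ lies in $\Dcr^K(T_1[1/p])$. Hence $(1-q)^{-1}(1-q\varphi_q)\alpha$ is a lift of $1$ fixed by $G_K$ and by $\varphi$. Representing the $a_i$ by cocycles, we obtain a moderate $\alpha_0\in X\otimes T_1$ with $a_1(g)=(g-1)\alpha_0$. Lemma \ref{split} also gives a moderate $\beta_0\in\BdR/t^h\otimes T_2$ with $a_2(g)=(g-1)\beta_0$.

The image $\bar\alpha_0\in Y\otimes T_1$ is $G_K$-invariant. By the open mapping theorem, $\bar\alpha_0\beta_0\in Y\otimes T_1\otimes T_2$ has a moderate lift $\gamma\in X\otimes T_1\otimes T_2$. The continuous cochain
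$$g\longmapsto\alpha_0\otimes a_2(g)-(g-1)\gamma$$
is moderate and vanishes in $Y\otimes T_1\otimes T_2$. It therefore takes values in $p^{-O(m)}T_1\otimes T_2$. Its coboundary is $a_1\cup a_2$.
\end{proof}

\subsection{Cotangent spaces and conductors.}
Let $\Omega_m$ be the module of continuous differentials of $R_m$ over $\cO$. Constants may now depend on $\bar\rho$ and $\mathbf k$.

\begin{prop}\label{cot}
Let $x:R_m\to\cO'$ be a point with values in the integers of a finite extension of $E$. The $\cO'$-module $\Omega_m\otimes_x\cO'$ has rank $a$, and its torsion is killed by $p^{O(m)}$, uniformly in $x$ and $\cO'$.
\end{prop}
\begin{proof}
The rank is $a$ because $R_m[1/p]$ is regular. For the torsion, it suffices to find $c=O(m)$ with the following property: for every $n$ and every continuous derivation $\delta:R_m\to\cO'/p^n$ at $x$, the derivation $p^c\delta$ lifts to $\cO'$.

Put $T:=\ad\,\rho_x$, $T_1:=\mathrm{Hom}_{\Zp}(T,\Zp(1))$ and $h:=1+\max_\sigma(k_{\sigma,1}-k_{\sigma,d})$. The derivation $\delta$ corresponds to the cocycle $z(g)=\delta(\rho(g))\rho_x(g)^{-1}$ with values in $T/p^n$.

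By compactness, $x$ and $\delta$ factor through the image $B$ of $R_m$ in a finite subproduct of $\prod_{\Sigma_m}\Zpb$. Let $I$ be the kernel of $B\otimes_\cO\cO'\to\cO'$. Let $g\in G_K$ act on $\mathrm M_d(B\otimes\cO')$ by $X\mapsto\rho_B(g)X\rho_x(g)^{-1}$. This is an object of $\mathrm{Lat}_m$, and so is $T_2:=\mathrm M_d(I)$. The coboundary of the identity matrix defines a class $a_2\in\HH^1_f(G_K,T_2)$. The equivariant map $\delta:T_2\to T/p^n$ sends $a_2$ to $[z]$.

The characters of $\mathrm{Gal}(K_m/K)$ in $\Dcr^{K_m}(\rho_x)$ are distinct. So $\Dcr^K(T[1/p])$ consists of diagonal endomorphisms, and $\varphi_q=1$ on it. Thus Proposition \ref{cup} applies to $T_1$, and $p^c[z]$ is orthogonal to $\HH^1_f(G_K,T_1)$ for some $c=O(m)$. By Bloch--Kato duality \cite[Proposition 3.8]{BK90}, $p^c[z]$ lies in the image of $\HH^1_f(G_K,T)$. Since coboundaries lift, $p^cz$ lifts to a $T$-valued cocycle with class in $\HH^1_f$. By \S2.1, the resulting map $R^\nu\to\cO'[\varepsilon]$ factors through $R_m$.
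\end{proof}

If $(\varpi,z_1,\dots,z_a)$ is a system of parameters of $R_m$, then $R_m$ is finite and torsion free over $\Lambda:=\cO[[z_1,\dots,z_a]]$, and $R_m[1/p]$ is projective over $\Lambda[1/p]$. Note also that $\widetilde R_m\subset R_m[1/p]$.

\begin{lemma}\label{int}
If $y\in R_m[1/p]$ is integral at every point of $\Sigma_m$, then $y\in\widetilde R_m$.
\end{lemma}
\begin{proof}
The coefficients of the characteristic polynomial of $y$ over $\Lambda[1/p]$ are bounded by $1$ on the open polydisc. Hence they lie in $\Lambda$.
\end{proof}

\begin{thm}\label{cond}
There are integers $c_m=O(m)$ such that $p^{c_m}(\widetilde R_m)_\fp\subseteq(R_m)_\fp$ for every minimal prime $\fp$ over $\varpi R_m$.
\end{thm}
\begin{proof}
Write $B:=R_m$ as a quotient of $\cO[[x_1,\dots,x_s]]$, with $s$ independent of $m$, and put $\mathfrak j:=\mathrm{Fitt}_a(\Omega_m)$.

We first recall why $\mathfrak j\widetilde B\subseteq B$. The ideal $\mathfrak j$ is generated by the Jacobians of tuples $(g_1,\dots,g_{s-a},z_1,\dots,z_a)$, where the $g_i$ are relations and the $z_i$ are among the variables. By prime avoidance, an arbitrarily small perturbation of the $z_i$ makes $(\varpi,z_1,\dots,z_a)$ a system of parameters of $B$. Since ideals of $B$ are closed, it suffices to show that $\mathrm{Fitt}_0(\Omega_{B/\Lambda})\widetilde B\subseteq B$ for $\Lambda$ as above.

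Let $I$ be the kernel of $B\otimes_\Lambda B\to B$. An element $j\in\mathrm{Fitt}_0(I/I^2)$ is the image of some $\sum a_i\otimes b_i\in\mathrm{Fitt}_0(I)\subseteq\mathrm{Ann}(I)$. For $y\in\widetilde B$ we have $jy=\sum a_i\mathrm{Tr}(b_iy)$, as one checks after splitting the \'etale algebra $B\otimes\mathrm{Frac}(\Lambda)$. These traces lie in $\Lambda$, so $jy\in B$.

By Proposition \ref{cot}, there is $c=O(m)$ such that $p^c\in x(\mathfrak j)\Zpb$ for all $x\in\Sigma_m$. It remains to show that $p^c\in\mathfrak j\widetilde B_{\mathfrak q}$ for each prime $\mathfrak q$ of $\widetilde B$ above $\fp$. The ring $\widetilde B_{\mathfrak q}$ is a discrete valuation ring; let $n$ be the valuation of $p$ in it. If the claim fails, there is $u\in\widetilde B\setminus\mathfrak q$ with $u\,\mathfrak j^n\subseteq p^{cn+1}\widetilde B$. Then $v_p(u(x))\geq1$ for all $x\in\Sigma_m$. By Lemma \ref{int}, $u\in p\widetilde B\subseteq\mathfrak q$, which is a contradiction.
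\end{proof}

\section{Construction of patched modules.}
Let $\psi_1,\dots,\psi_d:G_K\to\cO^\times$ be characters with
$$\psi_i|_{\cO_K^\times}=\chi^0_i\prod_\sigma\sigma^{k_{\sigma,i}},\qquad\prod_i\psi_i|_\mu=\nu .$$
We assume that the $\chi_i^0$ are trivial on $1+p^{m_0}\cO_K$, where $m_0\geq2$, and that they are pairwise distinct on $1+\fm_K$. Put $\rho_0:=\bigoplus\psi_i$. In this section, $R$ and $R_m$ are the rings attached to $\bar\rho_0$. Let $Y$ be the irreducible component of $\Spec\,R_{m_0}$ through $\rho_0$. It is unique because $R_{m_0}[1/p]$ is regular. Our goal is the following.

\begin{prop}\label{patch}
After enlarging $E$, there are a constant $C$, a complete noetherian local flat $\cO$-algebra $R'$, and finite $R\ho R'$-modules $\overline M$ and $M_m$ $(m\geq m_0)$ with the following properties.
\begin{itemize}
\item[(1)] $M_m$ is an $\cO$-flat $R_m\ho R'$-module. Its support is a union of irreducible components of dimension $a+\dim R'$. At the generic point of each of them, $M_m$ is generated by at most $C$ elements.
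\item[(2)] $M_m/\varpi$ has a filtration with at most $Cp^m$ steps whose graded pieces are direct sums of copies of $\overline M$. The total number of copies is at least $C^{-1}p^{mb}$.
\item[(3)] The support of $M_{m_0}$ contains $Y\hat\times Y'$ for an irreducible component $Y'$ of $\Spec\,R'$ of maximal dimension.
\end{itemize}
\end{prop}

\subsection{Principal series types.}
Let $H\subset\GL_d(\cO_K)$ be the pro-$p$ Iwahori subgroup. Let $X_m$ be the set of $d$-tuples $\chi=(\chi_i)$ of pairwise distinct characters of $(1+\fm_K)/(1+p^m\cO_K)$ with $\prod\chi_i|_\mu=\prod\chi^0_i|_\mu$.

For $\chi\in X_m$, let $c_{ij}\geq2$ be the conductor exponent of $\chi_i/\chi_j$. Let $J_\chi\subset H$ consist of the matrices whose $(i,j)$ entry has valuation at least $\lfloor c_{ij}/2\rfloor$ for $i<j$ and at least $\lceil c_{ij}/2\rceil$ for $i>j$. Extend $\chi$ to $J_\chi$, trivially on its upper and lower unipotent parts. For an irreducible smooth representation $\pi'$ of $\GL_d(K)$, the $\chi$-eigenspace of $J_\chi$ in $\pi'$ maps isomorphically to the $\chi$-eigenspace of $(1+\fm_K)^d$ in the Borel Jacquet module. This is the theory of principal series types \cite[\S\S3, 7]{Ro98}. For $\GL_d$ it holds in every residue characteristic; see also \cite{Ho73} and \cite{BuK99}.

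The representation $\bigoplus_{\chi\in X_m}\mathrm{Ind}_{J_\chi}^H\chi^{-1}$ is defined over $E$. Let $W_m$ be a stable $\cO$-lattice in it.

\begin{lemma}\label{types}\
\begin{itemize}
\item[(1)] We have $\dim(\pi'\otimes W_m)^H\leq d!$. If this space is non-zero, then $\pi'$ is a principal series whose characters restrict to an element of $X_m$.
\item[(2)] We have $\mathrm{rank}\,W_m\geq C^{-1}p^{mb}$ for a constant $C$.
\item[(3)] $W_m/\varpi$ has a filtration with $O(p^m)$ steps, such that $H$ acts trivially on the graded pieces.
\end{itemize}
\end{lemma}
\begin{proof}
Part (1) follows from the description by Jacquet modules.

For (2), there are $q^{(e_Km-1)d}$ tuples of characters. For large $m$, the proportion satisfying the condition on $\mu$ is $1/|\mu|$. The proportion with some $c_{ij}\leq e_Km-n$ is at most $d^2q^{-n}$. So, for a fixed large $n$, a positive proportion of the tuples lie in $X_m$ and have all $c_{ij}>e_Km-n$. We conclude because $[H:J_\chi]=\prod_{i<j}q^{c_{ij}-1}$ and $q^{e_K}=p^{n_K}$.

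For (3), put $H_j:=1+p^j\mathrm M_d(\cO_K)$. The group $H_m$ acts trivially on $W_m$, and it is the group of $p^{m-2}$-th powers in the uniform group $H_2$. So the augmentation ideal of $\F[H_2/H_m]$ has nilpotence index at most $n_Kd^2p^{m-2}$ \cite[Chapter 7]{DDMS}. Since $H/H_2$ is a fixed $p$-group, the augmentation ideal of $\F[H/H_m]$ has nilpotence index $O(p^m)$.
\end{proof}

\subsection{A global representation.}
Choose a prime $N>\max(d,p)$; it is odd. Extend the weights to $k_{\sigma,1}>\dots>k_{\sigma,N}$, and choose crystalline characters $\psi_j$ of weight $(k_{\sigma,j})_\sigma$ for $d<j\leq N$. After unramified twists of these characters, we may assume that
\begin{equation}\label{gen}
(\bar\psi_i/\bar\psi_j)(\pi_K)\notin\{1,\bar\chi_p(\pi_K)^{\pm1}\}\qquad\text{whenever }i<j\text{ and }j>d.
\end{equation}

Choose a CM field $F$, in which the $p$-adic places of $F^+$ split, with a place $v$ such that $F_v=K$. Choose a place $w_0\nmid p$, split over $F^+$, with residue cardinality congruent to $1$ modulo $N$. By the Grunwald--Wang theorem, $F^+$ has a cyclic extension of degree $N$ which splits completely at the places below $v$ and $w_0$. Let $F'$ be its compositum with $F$.

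By \cite[Lemma A.2.5]{BGGT}, there is a de Rham character $\psi$ of $G_{F'}$ with $\psi\psi^c=1$ and with any prescribed weights compatible with this relation. We may multiply it by $\phi/\phi^c$, where $\phi$ has finite order and prescribed components at finitely many places \cite[Lemma 4.1.1]{CHT}. In this way we obtain $r:=\mathrm{Ind}_{F'}^F\psi$, with regular weights, such that:
\begin{itemize}
\item[(i)] $r|_{G_{F_v}}=\bigoplus_{i=1}^N\psi_i\eta_i$, where the $\eta_i$ are unramified and residually trivial;
\item[(ii)] on the inertia group at $w_0$, $\bar r$ is a sum of $N$ distinct tame characters.
\end{itemize}
We now make a solvable totally real base change, disjoint from $F'$ and split at $v$ and $w_0$ \cite[Lemma 4.1.2]{CHT}. So we may also assume that $F^+\neq\mathbb Q$, that $F/F^+$ is unramified at all finite places, and that $r$ is unramified at all inert places.

\begin{lemma}\label{image}
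For every $n$, the group $\Gamma:=\bar r(G_{F(\zeta_{p^n})})$ is absolutely irreducible and of order prime to $p$. Each element of $\Gamma$ commutes with a regular semisimple element of $\Gamma$.
\end{lemma}
\begin{proof}
Since $N\nmid p(p-1)$, the field $F'$ is not contained in $F(\zeta_{p^n})$. So $\Gamma$ is a monomial group which permutes the coordinate lines through a cyclic group of order $N$. By (ii), it contains a regular diagonal element. A non-diagonal element of $\Gamma$ has characteristic polynomial $X^N-c$, so it is regular semisimple. All the claims follow.
\end{proof}

Let $G/F^+$ be the unitary group in $N$ variables for $F/F^+$ which is compact at infinity and quasi-split at all finite places. We use the following results of \cite[Corollaire 5.3, Th\'eor\`emes 5.4, 5.9]{La11}, \cite{Ca12} and \cite{Ca14}. Let $\pi$ be an automorphic representation of $G$ which is unramified at the inert places. It has an associated Galois representation $r_\pi$, which we normalize so that $r_\pi^c\cong r_\pi^\vee$. Suppose that $r_\pi$ is irreducible. Then $\pi$ has multiplicity one and is determined by $r_\pi$. Moreover, $r_\pi$ is de Rham, it is unramified at the inert places, and at each split place $w$ its Frobenius-semisimplified Weil--Deligne representation is the Langlands parameter of $\pi_w$.

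By automorphic induction \cite{AC89} and descent, $r=r_{\pi_0}$ for such a representation $\pi_0$. The highest weight $\xi$ of its coefficient system is given at $v$ by $\xi_{\sigma,N+1-i}=-k_{\sigma,i}+(N+1)/2-i$.

\subsection{$P$-ordinary automorphic forms.}
Choose a finite set $T$ of split places of $F^+$ containing those above $p$, and choose a place of $F$ above each of them. Choose a level $U^v$ away from $v$, hyperspecial outside $T$, with $\pi_0^{U^v}\neq0$. We require that, at some place of $T$ other than $v$, its image in $\mathrm{PGL}_N$ is torsion free. Let $V$ be the dual Weyl module of weight $\xi$ over $\cO$, and let $\omega$ be the central character of $\pi_0$.

Let $P\subset\GL_N$ be the upper parabolic subgroup of type $(d,1,\dots,1)$, with unipotent radical $N_P$. Let $J_n\subset\GL_N(\cO_K)$ consist of the matrices which, modulo $p^n$, lie in $P$ and have Levi component in $L_0:=H\times(1+\fm_K)^{N-d}$.

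Let $W$ be a smooth representation of $H$ on a finitely generated $\cO$-module. We let $(h,z_{d+1},\dots,z_N)\in L_0$ act on $W$ as $\omega_v(z_N)^{-1}$ times the action of $z_N^{-1}h\in H$. For large $n$, this gives an action of $J_n$. Let $S_n(W)$ be the module of algebraic automorphic forms on $G$ of level $U^vJ_n$, with coefficients in $V\otimes W$ and central character $\omega$. By the choice of $U^v$, all arithmetic stabilizers are central. So $S_n(W)$ is a finite direct sum of copies of $V\otimes W$, and it is exact in $W$. For $\cO$-free $W$ we have
\begin{equation}\label{spec}
S_n(W)\otimes\overline{\mathbb Q}_p=\bigoplus_\pi(\pi^{\infty,v})^{U^v}\otimes(\pi_v\otimes W)^{J_n},
\end{equation}
where $\pi$ runs, with multiplicity, over the automorphic representations of weight $\xi$ and central character $\omega$.

For $d\leq j<N$, put $t_j:=\mathrm{diag}(\pi_K1_j,1_{N-j})$. The Hecke operator $[J_nt_jJ_n]$, divided by the value at $t_j$ of the lowest weight of $V$, preserves $S_n(W)$. Let $U_j$ be its product with the unit $(\mathrm N_{K/\Qp}(\pi_K)/q)^{j(N-j)/2}$.

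By Casselman's canonical lifting, the part of $(\pi_v\otimes W)^{J_n}$ on which the $U_j$ are invertible is isomorphic to $((\pi_v)_{N_P}\otimes W)^{L_0}$. On a constituent $\pi'\otimes\theta_{d+1}\otimes\dots\otimes\theta_N$ of the normalized Jacquet module, the eigenvalue of $U_j$ is
\begin{equation}\label{eig}
(\omega_{\pi'}\theta_{d+1}\cdots\theta_j)(\pi_K)\prod_\sigma\sigma(\pi_K)^{k_{\sigma,1}+\dots+k_{\sigma,j}}.
\end{equation}

Let $S(W)$ be the localization of $S_n(W)$ at the maximal ideal determined by $\bar r$ and by the congruences $U_j\equiv(\psi_1\cdots\psi_j)(\pi_K)$. The operator $(\prod_jU_j)^{e_K}$ maps $S_{n+1}(W)$ into $S_n(W)$. Hence $S(W)$ is independent of $n$, and it is an exact functor of $W$. By (i) and \eqref{eig}, $\pi_0$ contributes to $S(W_{m_0})$.

\begin{lemma}\label{flag}
Let $W$ be $\cO$-free, and suppose that $\pi$ contributes to $S(W)$. Then the lift $r_\pi|_{G_K}$ of $\bar r|_{G_K}$ has a stable flag $\mathcal F_d\subset\dots\subset\mathcal F_N$ lifting the standard one, and $\mathcal F_j/\mathcal F_{j-1}$ agrees with $\psi_j$ on inertia for $d<j<N$. If $W=W_m$, then $\mathcal F_d$ defines a point of $\Sigma_m$, and the contribution of $\pi$ has dimension bounded independently of $m$ and $\pi$.
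\end{lemma}
\begin{proof}
Take a constituent of the Jacquet module which contributes to $S(W)$. The semisimplified Weil--Deligne representation of $r_\pi|_{G_K}$ is the sum of those of $\pi'$ and the $\theta_i$.

Since \eqref{eig} is a unit, the sum of the $j$ slopes belonging to $\pi',\theta_{d+1},\dots,\theta_j$ is the height of the Hodge polygon at $j$. The Newton polygon lies above the Hodge polygon, and the latter has a vertex at $j$. So these slopes are strictly smaller than all the others. The corresponding step of the slope filtration is therefore a weakly admissible subobject, with weights $k_{\sigma,1},\dots,k_{\sigma,j}$. It defines $\mathcal F_j$, and $(\det\mathcal F_j)(\pi_K)$ equals \eqref{eig}.

We have $\det r_\pi=\det r$. So, by \eqref{gen} and the congruences for the $U_j$, the character $\mathcal F_j/\mathcal F_{j-1}$ lifts $\bar\psi_j$, and the flag lifts the standard one. For $j<N$, the quotient of this character by $\psi_j$ is tame and residually trivial, hence unramified.

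If $W=W_m$, Lemma \ref{types} (1) shows that $\mathcal F_d$ lies in $\Sigma_m$. The dimension bound follows from \eqref{spec}, multiplicity one, Bernstein's uniform admissibility at the places of $T\setminus\{v\}$, and the bound $N!\,d!$ at $v$.
\end{proof}

\subsection{Patching.}
We first describe the local rings. All lifts below have determinant $\det r$.

Let $R_v$ classify the lifts of $\bar r|_{G_K}$ with a flag as in Lemma \ref{flag}. By \eqref{gen}, the flag is unique and $\HH^2(G_K,\mathrm{Lie}\,N_P)=0$. So $R_v$ is a quotient of the lifting ring. The basis of $\mathcal F_d$ which projects to the standard one makes $R_v$ a power series ring over $R$ in
$$(n_K+2)\dim N_P+N-d-1=N^2-1+n_K\tfrac{N(N-1)}2-a$$
variables. Here the flag contributes $\dim N_P$, the cocycles contribute $(n_K+1)\dim N_P$, and the unramified twists contribute $N-d-1$.

For $w\in T$ prime to $p$, let $R_w$ be the maximal reduced $\cO$-flat quotient of the lifting ring. Its relative dimension is $N^2-1$ \cite[\S1.3]{BGGT}. For $w\mid p$ with $w\neq v$, let $R_w$ be the reduced $\cO$-flat quotient classifying potentially semistable lifts which have the weights of $r$ and one of the finitely many inertial types allowed by $U_w$. Its relative dimension is $N^2-1+[F_w:\Qp]N(N-1)/2$ \cite[Theorem 3.3.4]{Ki08}. We enlarge $E$ so that the irreducible components of the $R_w$ and of $R_{m_0}$ are geometrically irreducible.

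Next, let $Q$ be a finite set of split places disjoint from $T$. Let $R_Q$ classify the conjugate self-dual deformations $\rho$ of $\bar r$ which have determinant $\det r$ and are unramified outside $T\cup Q$. Since $p\nmid N$, the matrix $A$ with $\rho^c=A\,{}^t\rho^{-1}A^{-1}$ is unique once its reduction and its determinant are fixed. It is symmetric, because ${}^tA=\lambda A$ with $\lambda^2=\lambda^N=1$. So, for every $p$, these deformations extend canonically to homomorphisms $G_{F^+}\to\GL_N\rtimes\mathrm{Gal}(F/F^+)$. Their tangent space is computed by the $G_{F^+}$-cohomology of the self-dual module $\fg:=\mathfrak{sl}_N(\F)$. Adding $\mathrm{PGL}_N$-framings at $T$ gives a power series ring $R_Q^\square$ over $R_Q$ in $|T|(N^2-1)$ variables.

\begin{lemma}\label{TW}
There is an integer $s$ such that, for every $n\geq1$, there is a set $Q_n$ of $s$ places with the following properties. Each $w\in Q_n$ splits completely in $F(\zeta_{p^n})$, and $\bar r(\mathrm{Frob}_w)$ is regular semisimple. The ring $R_{Q_n}^\square$ is topologically generated over the local lifting rings at $T$ by
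$$g:=(N-1)s-[F^+:\mathbb Q]\tfrac{N(N-1)}2$$
elements.
\end{lemma}
\begin{proof}
Let $s:=\dim\HH^1(G_{F^+,T},\fg(1))$, and let $\kappa$ be a non-zero class in this group. Let $F''$ be the field cut out by $\bar r$ over $F(\zeta_{p^n})$. By Lemma \ref{image}, the normal subgroup $\Gamma$ of $\mathrm{Gal}(F''/F^+)$ has order prime to $p$ and has no invariants in $\fg$. So $\kappa|_{G_{F''}}\neq0$.

As $\Gamma$ spans the matrix algebra, there is $\gamma_0\in\Gamma$ such that $X\mapsto\mathrm{tr}(\gamma_0X)$ is non-zero on $\kappa(G_{F''})$. Take a regular semisimple $\gamma\in\Gamma$ commuting with $\gamma_0$. The same functional vanishes on $(\gamma-1)\fg$. Hence some lift $\tau\in G_{F(\zeta_{p^n})}$ of $\gamma$ satisfies $\kappa(\tau)\notin(\gamma-1)\fg$. By the Chebotarev theorem, we can choose $Q_n$ so that $\HH^1(G_{F^+,T},\fg(1))$ injects into $\bigoplus_{w\in Q_n}\HH^1(F_w,\fg(1))$.

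The dual Selmer group then vanishes, and so do the global invariants of $\fg$ and $\fg(1)$. By the Greenberg--Wiles formula, the number of generators is
$$\sum_{w\in Q_n\text{ or }w\mid\infty}\big(\dim\HH^1(F^+_w,\fg)-\dim\HH^0(F^+_w,\fg)\big).$$
Each $w\in Q_n$ contributes $N-1$. A complex conjugation acts on $\fg$ by $X\mapsto-A\,{}^tXA^{-1}$ with $A$ symmetric. Its cocycles are the $X\in\fg$ with $XA$ symmetric, which form a space of dimension $N(N+1)/2-1$, also when $p=2$. So each infinite place contributes $N(N+1)/2-1-\dim\fg=-N(N-1)/2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{patch}]
For $w\in Q_n$, let $\Delta_w$ be the maximal $p$-quotient of the diagonal torus of $\mathrm{PGL}_N$ over the residue field, and put $\Delta_n:=\prod_w\Delta_w$. Define $S_{Q_n}(W)$ in the same way as $S(W)$, with the following changes at each $w\in Q_n$. The level is the kernel of the map from the Iwahori subgroup to $\Delta_w$, and we localize at an ordering of the eigenvalues of $\bar r(\mathrm{Frob}_w)$.

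These modules have the usual properties. If $W$ is free over $\cO$ (resp.\ $\F$), then $S_{Q_n}(W)$ is free over $\cO[\Delta_n]$ (resp.\ $\F[\Delta_n]$), because the stabilizers are central. It is an $R_{Q_n}$-module, compatibly with the map $\cO[\Delta_n]\to R_{Q_n}$ given by inertia. Its $\Delta_n$-coinvariants are isomorphic to $S(W)$.

The last property needs no hypothesis on $p$. Indeed, each $\pi_w$ which occurs at Iwahori level is an irreducible unramified principal series, with Satake parameters $\alpha_i$ distinct modulo $\varpi$. So the ranks agree. The projection from spherical level, followed by the trace, acts by Macdonald's factor $\prod_{i<j}(q_w\alpha_i-\alpha_j)/(\alpha_i-\alpha_j)$. This is a unit because $q_w\equiv1\bmod p$.

Define $R'$ by
$$R\ho R'=\big(\widehat{\textstyle\bigotimes}_{w\in T}R_w\big)[[X_1,\dots,X_g]].$$
Let $S_\infty$ be the power series ring over $\cO$ in $(N-1)s+|T|(N^2-1)$ variables, with augmentation ideal $\mathfrak a$. The dimension formulas above give
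$$\dim S_\infty=a+\dim R'=\dim R_m\ho R'.$$
For $\cO$-free $W$, the spherical Hecke algebras are reduced and $\cO$-flat. So Lemmas \ref{flag} and \ref{TW} make $S_{Q_n}(W)\otimes_{R_{Q_n}}R^\square_{Q_n}$ a module over $R\ho R'$, and over $R_m\ho R'$ if $W=W_m$. Every smooth $W$ is a quotient of an $\cO$-free one, so $R\ho R'$ acts for all $W$.

We patch these modules along a non-principal ultrafilter, for all $W$ at once (see \cite[\S2]{CEGGPS} and \cite[\S9]{Sch18}). This gives a map $S_\infty\to R\ho R'$ and a functor $W\mapsto M(W)$ to finite $R\ho R'$-modules. It is exact on $\F$-representations. For $\cO$-free $W$, the module $M(W)$ is finite free over $S_\infty$, and
$$M(W)/\varpi=M(W/\varpi),\qquad M(W)/\mathfrak a=S(W).$$
Put $M_m:=M(W_m)$ and $\overline M:=M(\F)$. Property (2) follows from Lemma \ref{types}.

The assertion on the support in (1) follows from the freeness over $S_\infty$ and the equality of dimensions. Each component of the support is finite and surjective over $\Spec\,S_\infty$, so it has a point above $\mathfrak a$. The fibre of $M_m$ at this point is a quotient of a Hecke eigenspace in $S(W_m)[1/p]$. Its dimension is bounded by Lemma \ref{flag}, and Nakayama's lemma completes the proof of (1).

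Finally, we may choose the universal lifts so that they specialize to $r$. Since $\pi_0$ contributes to $S(W_{m_0})$, the support of $M_{m_0}$ has a point above $\bigoplus_{i\leq d}\psi_i\eta_i$. The irreducible family of unramified twists joins this representation to $\rho_0$, so it lies on $Y$ and on no other component. The irreducible components of $R_{m_0}\ho R'$ are products of components \cite[Lemma 3.3]{BGHT}. This proves (3).
\end{proof}

\section{Thickness of the special fibres.}
\subsection{Multiplicities on the Emerton--Gee stack.}
Let $\mathcal X$ be the stack of \'etale $(\varphi,\Gamma)$-modules of rank $d$ over $\cO$. We use the following results of \cite{EG23}.
\begin{itemize}
\item[(a)] $\mathcal X$ is a noetherian formal algebraic stack. Its reduced substack $\mathcal X_{\mathrm{red}}$ is of finite type over $\F$ and equidimensional of dimension $a-d^2$. For every $\bar\rho$, the map $\mathrm{Spf}\,R\to\mathcal X$ is versal, of relative dimension $d^2$ (Theorem 1.2.1, Proposition 3.6.3).
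\item[(b)] For each inertial type $\tau$, there is a closed $p$-adic formal algebraic substack $\mathcal X^{\mathbf k,\tau}$ whose pullback to $R$ is Kisin's potentially crystalline ring (Proposition 4.8.10, Theorem 4.8.12).
\item[(c)] On each irreducible component of $\mathcal X_{\mathrm{red}}$, a general point has a unique stable full flag. If its graded pieces are $\bar\psi_1,\dots,\bar\psi_d$, with $\bar\psi_1$ the subobject, and if $\bar\psi_{j-1}/\bar\psi_j=\bar\chi_p$, then the extension of $\bar\psi_j$ by $\bar\psi_{j-1}$ is tr\`es ramifi\'ee (Theorems 5.5.12, 6.5.1).
\end{itemize}

Let $J\subset R$ be the ideal of $\mathcal X_{\mathrm{red}}$. The ring $R/J$ is reduced and equidimensional of dimension $a$. Each minimal prime $\fp$ over $J$ lies over a unique irreducible component $\mathcal C$ of $\mathcal X_{\mathrm{red}}$. By (b), the minimal primes of $R_m/\varpi$ are among these primes.

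\begin{lemma}\label{indep}
The number $\ell_{\mathcal C}(m,n):=\len\,(R_m)_\fp/(\varpi,\fp^n)$ depends on the pair $(\bar\rho,\fp)$ only through $\mathcal C$.
\end{lemma}
\begin{proof}
The set of inertial types allowed in $\Sigma_m$ is finite and independent of $\bar\rho$. These types are defined over a totally ramified extension of $E$, and passing to this extension does not change the special fibre of $R_m$.

Let $\mathcal I$ be the intersection of the ideal sheaves of the corresponding substacks $\mathcal X^{\mathbf k,\tau}$, and let $\mathcal J$ be the ideal sheaf of $\mathcal X_{\mathrm{red}}$. Then $\mathcal I+(\varpi)+\mathcal J^n$ defines an algebraic stack $\mathcal Z$ of finite type over $\F$. Up to formal variables, $R$ is a completed local ring of a noetherian smooth chart of $\mathcal X$. Finite intersections of ideals commute with flat base change, so $R_m/(\varpi,J^n)$ is a versal ring of $\mathcal Z$.

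Since $JR_\fp=\fp R_\fp$, the length in question is the multiplicity of this ring at $\fp$. Versal rings preserve multiplicities of components \cite[Tag 0DRD]{St}. So the length is the multiplicity of $\mathcal Z$ along $\mathcal C$.
\end{proof}

\begin{lemma}\label{degen}
Let $\mathcal C$ be an irreducible component of $\mathcal X_{\mathrm{red}}$. After enlarging $E$, there is $\rho_0=\bigoplus\psi_i$ as in \S3 such that the special fibre of $Y$ has a generic point lying over $\mathcal C$.
\end{lemma}
\begin{proof}
Take an upper triangular $\bar\rho_1\in\mathcal C$ as in (c) which lies on no other component. Choose lifts $\psi_i$ of its diagonal characters satisfying the conditions at the start of \S3. This is possible because the restrictions of the $\chi_i^0$ to $1+\fm_K$ may be chosen freely.

We claim that, after unramified twists of the $\psi_i$, there is an upper triangular lift $\rho_1$ of $\bar\rho_1$ with diagonal $(\psi_i)$. Suppose that the subrepresentation $\bar\rho'$ of dimension $j-1$ has been lifted. We lift the next extension class $\bar c$ successively modulo $\varpi^n$. The obstructions lie in $\HH^2(G_K,\bar\rho'\otimes\bar\psi_j^{-1})$. By duality and the uniqueness of the flag, this group maps isomorphically to $\HH^2(G_K,\bar\psi_{j-1}/\bar\psi_j)$. Replacing $\psi_j$ by an unramified twist congruent to $\psi_j(1+\varpi^nu)$ modulo $\varpi^{n+1}$ changes the $n$-th obstruction by $\pm u\cup\bar c$. If the group is non-zero, these classes exhaust it, because the extension is tr\`es ramifi\'ee. This proves the claim.

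Multiply the $(i,j)$ entry of $\rho_1$ by $z^{j-i}$. This gives a representation $\rho_z$ over $\cO[z]$, equal to $\rho_0$ at $z=0$ and to $\rho_1$ at $z=1$. By ($*$), it defines a map $R_{m_0}\to\cO[[z]]$, which factors through $Y$. Let $\fp$ be a generic point of the special fibre of $Y$ which is contained in the kernel of $R_{m_0}\to\F[[z]]$. Let $\mathcal C'$ be the component below $\fp$.

The family $\bar\rho_z$ has open kernel, so it defines a map $\mathbb A^1_\F\to\mathcal X$. The preimage of $\mathcal C'$ is closed and contains the formal neighbourhood of $0$, so it is all of $\mathbb A^1_\F$. Thus $\bar\rho_1\in\mathcal C'$, and $\mathcal C'=\mathcal C$.
\end{proof}

\subsection{The lower bound.}
\begin{thm}\label{thick}
For each irreducible component $\mathcal C$ of $\mathcal X_{\mathrm{red}}$, there is an integer $C>0$ such that $\ell_{\mathcal C}(m,Cmp^m)\geq C^{-1}p^{mb}$ for all large $m$.
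\end{thm}
\begin{proof}
By Lemma \ref{indep}, we may compute at the pair $(\bar\rho_0,\fp)$ given by Lemma \ref{degen}. We apply Proposition \ref{patch}. By part (3), the support of $M_{m_0}/\varpi$ contains a prime $\fP$ above $\fp$ of dimension $a+\dim R'-1$. It is minimal over $\fp(R\ho R')$. By parts (1) and (2), $\overline M_\fP$ has finite non-zero length.

Let $m\geq m_0$. Let $A$, $A'$ and $M$ be the completions of $(R_m)_\fp$, $(R_m\ho R')_\fP$ and $(M_m)_\fP$. The map $A\to A'$ is a flat local map of one-dimensional rings, and $\len\,A'/\fp A'$ is independent of $m$. By part (2),
\begin{equation}\label{two}
\len_{A'}M/\varpi M\geq C^{-1}p^{mb},\qquad\fp^{n_1}M\subseteq\varpi M\quad\text{for some }n_1=O(p^m).
\end{equation}

Let $B\subseteq B'$ be the images of $A$ and $A'$ in $\mathrm{End}(M)$. By excellence, $A$ is reduced and $\widetilde A$ is the completion of $(\widetilde R_m)_\fp$. As $B$ is an $\cO$-flat quotient of $A$, it is reduced and $\widetilde B$ is a direct factor of $\widetilde A$. So Theorem \ref{cond} gives $p^{c_m}\widetilde B\subseteq B$.

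Let $y\in\fp^{n_1}$. Then $y/\varpi$ preserves $M$, so it is integral over $B'$. Every minimal prime $\mathfrak q$ of $B$ is the contraction of a minimal prime $\mathfrak q'$ of $B'$. The normalizations of $B/\mathfrak q$ and $B'/\mathfrak q'$ are complete discrete valuation rings, and the valuation of the second restricts to that of the first. Hence $y/\varpi\in\widetilde B$. It follows that
$$\fp^nB\subseteq\varpi p^{c_m}\widetilde B\subseteq\varpi B\qquad\text{for some }n=O(mp^m).$$
Therefore $\ell_{\mathcal C}(m,n)\geq\len\,B/\varpi B$.

On the other hand, $M$ is an $\cO$-flat module over the $\cO$-flat ring $B\otimes_AA'$. By part (1), it is generated by at most $C$ elements at each minimal prime. The associativity formula for multiplicities gives
$$\len_{A'}M/\varpi M\leq C\,\len\,(B\otimes_AA')/\varpi=C\,\len(A'/\fp A')\,\len(B/\varpi B).$$
Together with \eqref{two}, this proves the theorem, after increasing $C$.
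\end{proof}

\section{Integral Zariski density of crystabelline representations.}
We return to an arbitrary $\bar\rho$. The first lemma is well known in the crystalline case (compare \cite[\S4]{Na13}), and its proof is the same here.

\begin{lemma}\label{benign}
The benign points are Zariski dense in every admissible open subset of the rigid generic fibre of $R_m$.
\end{lemma}
\begin{proof}
After extending scalars, this space carries a family of filtered $(\varphi,\mathrm{Gal}(K_m/K))$-modules \cite{Ki08}. Locally, being benign means that finitely many functions do not vanish. These are non-zero polynomials in the Frobenius eigenvalues and in the coordinates of the Hodge flags. Over Artin rings, the eigenvalues and the flags can be deformed arbitrarily, because weak admissibility is stable under extensions. So these functions are non-zero in every completed local ring, and these rings are domains.
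\end{proof}

\begin{proof}[Proof of Theorem \ref{A}]
Choose a minimal prime $\fp$ over $J$, lying over a component $\mathcal C$. The kernel of $R/\varpi\to R^\nu/\varpi$ is nilpotent, so $\fp$ defines a prime of $R^\nu/\varpi$. The local ring $D:=(R^\nu/\varpi)_\fp$ is a domain of dimension $b$, and $f\neq0$ in $D$. Hence there is a constant $C_1$ such that, for all $k,n\geq1$,
\begin{equation}\label{HS}
\len\,D/(f^k,\fp^n)\leq k\cdot\len\,D/(f,\fp^n)\leq C_1\,k\,n^{b-1}.
\end{equation}

Let $m$ be large. By Theorem \ref{thick}, $\fp$ is a minimal prime over $\varpi R_m$. Suppose that $k\geq1$ is an integer such that
$$v_p(f(x))\geq(c_m+1)/k\qquad\text{for all }x\in\Sigma_m.$$
By Lemma \ref{int}, $f^k\in p^{c_m+1}\widetilde R_m$. By Theorem \ref{cond}, $f^k\in p(R_m)_\fp$. So $(R_m)_\fp/(\varpi,\fp^n)$ is a quotient of $D/(f^k,\fp^n)$. Taking $n=Cmp^m$, Theorem \ref{thick} and \eqref{HS} give
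$$C^{-1}p^{mb}\leq C_1\,k\,(Cmp^m)^{b-1}.$$
Thus $k\geq C_2\,p^m/m^{b-1}$ for a constant $C_2>0$.

So the supposition is false for $k=\lfloor C_2p^m/(2m^{b-1})\rfloor$, which is positive for large $m$. Hence there is $x\in\Sigma_m$ with
$$v_p(f(x))<(c_m+1)/k=O(m^bp^{-m}).$$
This inequality is an open condition, so by Lemma \ref{benign} we may take $x$ benign.
\end{proof}

\begin{proof}[Proof of Corollary \ref{B}]
Write a non-zero $f\in R^\nu[1/p]$ as $\varpi^jf_0$ with $f_0\in R^\nu\setminus\varpi R^\nu$. By Theorem \ref{A}, $\inf_{x\in\Sigma}v_p(f(x))=v_p(\varpi^j)$. Both assertions follow.
\end{proof}

\begin{proof}[Proof of Corollary \ref{C}]
We run the infinite fern argument of \cite{Ch13} and \cite{Na13} near a point supplied by Theorem \ref{A}. Let $\Sigma'$ be the union of the sets $\Sigma_m$ over all $m$ and all regular weights. By Theorem \ref{A}, there is an affinoid open $U\subset\mathfrak X^\nu$ which meets $\Sigma'$ and on which $v_p(f)<\epsilon$. Let $Z$ be the reduced Zariski closure of $\Sigma'\cap U$ in $U$. By Lemma \ref{benign}, the benign points of $\Sigma'\cap U$ are dense in $Z$. So $Z$ is smooth at one of them, say $z$. We may assume that $z$ and its triangulations are defined over $E$.

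Let $\mathcal T$ be a triangulation of $\rho_z$. Its parameter is regular, because the inertial characters $\chi_i$ of $\rho_z$ are distinct. The lifts of $\bar\rho$ with a rigidified triangulation of regular parameter form a smooth rigid space, which is smooth over the space of characters of $(\cO_K^\times)^d$ \cite[proof of Th\'eor\`eme 2.6]{BHS17}. Take a small connected affinoid neighbourhood $Y_{\mathcal T}$ of $(z,\mathcal T)$ in this space which maps into $U$.

The tuples $(\chi_i\prod_\sigma\sigma^{k'_{\sigma,i}})_i$ with $k'_{\sigma,1}>\dots>k'_{\sigma,d}$ accumulate at the weight of $(z,\mathcal T)$. Since smooth maps are open, their preimage is Zariski dense in $Y_{\mathcal T}$. By ($*$), this preimage maps into $\Sigma'$. So $Y_{\mathcal T}$ maps into $Z$.

Therefore the tangent space of $Z$ at $z$ contains the trianguline tangent spaces for all $\mathcal T$. By \cite[Theorem 1.4]{Na13}, these span the tangent space of $\mathfrak X^\nu$. Hence $\dim_zZ=\dim\mathfrak X^\nu$. Since $\mathfrak X^\nu$ is irreducible, the corollary follows.
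\end{proof}

\begin{corollary}\label{det}
Let $\psi:G_K\to\cO^\times$ be a de Rham lift of $\det\bar\rho$ with weights $\sum_ik_{\sigma,i}$, and let $R^\psi$ be the lifting ring with determinant $\psi$. An element of $R^\psi[1/p]$ which is integral at all crystabelline points of weight $\mathbf k$ lies in $R^\psi$.
\end{corollary}
\begin{proof}
Put $\nu:=\psi|_\mu$. Let $\Theta$ be the power series ring classifying the residually trivial characters which are trivial on $\mu$. By \cite[\S5]{BIP23a}, $R^\psi$ is $\cO$-flat, $R^\psi/\varpi$ is a domain, and twisting makes $R^\psi\ho\Theta$ a finite free $R^\nu$-algebra.

It suffices to show that $f\in R^\psi$ is divisible by $\varpi$ if all its values at the crystabelline points of weight $\mathbf k$ are. A point above $x\in\Sigma$ is a pair $(\rho',\theta)$ with $\rho'\otimes\theta=\rho_x$. The character $\theta^d=\psi^{-1}\det\rho_x$ has finite order on inertia, so $\rho'$ is crystabelline of weight $\mathbf k$. By Corollary \ref{B}, the non-leading coefficients of the characteristic polynomial of $f$ over $R^\nu$ are divisible by $\varpi$. So $f$ is nilpotent modulo $\varpi$, and hence $f\in\varpi R^\psi$.
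\end{proof}

We end by showing that unbounded ramification is necessary, and that the rate in Theorem \ref{A} is optimal up to the factor $m^b$.

\begin{prop}\label{sharp}
The element $f:=(\det\rho^{\mathrm{univ}})(1+p^2)-1$ of $R^\nu$ is not divisible by $\varpi$. It satisfies $v_p(f(x))\geq2$ at every crystalline point, and $v_p(f(x))\geq p^{-m}$ at every point which is crystalline over $K_m$, whatever the weights.
\end{prop}
\begin{proof}
Choose a character $\theta:G_K\to1+z\F[[z]]$ with $\theta(1+p^2)\neq1$. Then $\bar\rho\otimes\theta$ is a point of $R^\nu/\varpi$ at which $f=\theta(1+p^2)^d-1\neq0$.

If $\rho_x$ is crystalline over $K_m$, then $(\det\rho_x)(1+p^2)=\zeta(1+p^2)^n$ with $n\in\mathbb Z$ and $\zeta^{p^m}=1$. If $\rho_x$ is crystalline, then $\zeta=1$. Both bounds follow.
\end{proof}

\end{document}
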